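\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ci}{\mathscr{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Leb}{\operatorname{Leb}}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title[Billiard flows with moving scatterers]{Exponential loss of memory and quenched limit theorems for Sinai billiard flows with moving scatterers}
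\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 37C83, 37H12, 37D30; Secondary: 60F05, 37C30}
\keywords{Dispersing billiard, loss of memory, neutral direction, random dynamical system, central limit theorem}

\begin{document}

\begin{abstract}
We prove that a light ray in a finite horizon Sinai billiard, whose scatterers move and deform slowly but otherwise arbitrarily, forgets its initial distribution exponentially fast in continuous time. For stationary ergodic motions we deduce a quenched central limit theorem and non-degenerate diffusion in the corresponding Lorentz gas. The dynamics has singularities and a neutral direction on which it does not act isometrically. The results are derived from an abstract theorem whose proof replaces Fourier analysis in the neutral direction by a quadratically convergent iteration over scales.
\end{abstract}

\maketitle

\section{Introduction}

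The subject of this paper is the long-time statistics of a billiard whose obstacles are in motion. A \emph{time-dependent dynamical system} is a family of maps $\mathcal T_{t_0,t_1}:M_{t_0}\to M_{t_1}$ with $\mathcal T_{t_1,t_2}\circ\mathcal T_{t_0,t_1}=\mathcal T_{t_0,t_2}$. It usually has no invariant measure, and the role of mixing is played by \emph{loss of memory}, that is, the decay of
\[
\int g\circ\mathcal T_{t_0,T}\cdot(f_1-f_2)\,d\Leb\qquad(T-t_0\to\infty)
\]
for regular observables $g$ and probability densities $f_1,f_2$. When the time dependence comes from a random environment, limit theorems valid in almost every environment are called \emph{quenched}.

For dispersing billiards at rest, Sinai \cite{Si} proved mixing, and Bunimovich and Sinai \cite{BS} the central limit theorem. For the flow, Chernov \cite{Ch} obtained stretched exponential decay of correlations. Exponential decay is a theorem of Baladi, Demers and Liverani \cite{BDL}, extended to standard pairs in \cite{BNST}. For moving scatterers, Stenlund, Young and Zhang \cite{SYZ} proved exponential loss of memory for compositions of \emph{collision maps}, in a model where the table is changed once during each free flight. Further results on memory loss and limit theorems for such compositions are in \cite{St,DPZ,DL1,DL2}; see the survey \cite{DL3}. In these works the environment is indexed by the number of collisions. The time of a collision is not a dynamical variable, and there is no neutral direction.

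Chung, Nakano and Wittsten \cite{CNW} proved quenched limit theorems in the presence of a neutral direction, for small random perturbations of U(1) extensions of expanding circle maps. They proposed these as toy models of billiard flows with randomly deforming scatterers. Here we treat such a flow itself, with scatterers that move in physical time.

The difficulty is that time translation is then no longer a symmetry. In \cite{CNW} the dynamics is decomposed into Fourier modes along the neutral direction, and in \cite{Do,Li,BDL} the Laplace transform serves the same purpose. In our system the delay between two rays is rescaled at each collision by a Doppler factor, volume is not preserved, and neither tool is available. The closest result with a non-isometric neutral direction is the recent theorem of Tsujii and Zhang \cite{TZ}. It gives exponential convergence to equilibrium for the iterates of one smooth diffeomorphism near the time-one map of a generic volume-preserving three-dimensional Anosov flow, and it covers neither singularities nor time dependence. We know of no earlier result on loss of memory in continuous time for a dispersing billiard with moving scatterers.

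\subsection{Sinai billiard flows with moving scatterers}\label{ss:model}

A \emph{table} is a list $B_1,\dots,B_I$ of compact convex subsets of $\R^2$, with $\Ci^3$ boundaries of positive curvature, such that the \emph{scatterers} $B_i+k$, $k\in\Z^2$, are pairwise disjoint and every line meets the interior of one of them. Put $e(\psi)=(\cos\psi,\sin\psi)$ for $\psi\in\Sone=\R/2\pi\Z$. We describe $B_i$ by its support function $H_i(\psi)=\max_{q\in B_i}q\cdot e(\psi)$. Fix a set $\mathbb K$ of tables which is compact in the $\Ci^3$ topology of support functions. An \emph{$\epsilon$-slow motion} consists of functions $H_i\in\Ci^3(\Sone\times\R)$ such that
\[
(H_i(\cdot,t))_{i\le I}\in\mathbb K\quad(t\in\R),\qquad \|\partial_tH_i\|_{\Ci^2(\Sone\times\R)}\le\epsilon .
\]
No periodicity or stationarity is assumed, and the total deformation need not be small.

The particle is a light ray, which moves with unit velocity $v$ between collisions. Suppose that it hits a boundary point with outer normal $\nn=e(\psi)$ and normal velocity $w=\partial_tH_i(\psi,t)$. Its new velocity $v^+$ is given by the law of reflection in a moving mirror:
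\begin{equation}\label{eq:law}
Dv^+=v+\frac{2c}{1-w^2}\,\nn,\qquad D=1+\frac{2cw}{1-w^2},\qquad c=w-v\cdot\nn\ge0 .
\end{equation}
Here $|v^+|=1$, and $D$ is the Doppler factor. This is the geometric optics of the wave equation outside moving obstacles (cf.~\cite{CS}). For $w=0$ it is the usual billiard law. Tangential collisions ($c=0$) have no effect and are not counted.

Let $M_t\subset\T^2\times\Sone$ be the phase space at time $t$. Given a probability density $f$ on $M_{t_0}$, we write $\E_f$ and $\Cov_f$ for expectation and covariance when the trajectory $(q(t),v(t))$ has density $f$ at time $t_0$. Hölder norms are denoted by $\|\cdot\|_\vartheta$.

\begin{mainthm}[Exponential loss of memory]\label{thm:A}
There is $\epsilon_0=\epsilon_0(\mathbb K)>0$, and for each $\vartheta\in(0,1]$ there are $C,\kappa>0$, such that the following holds. For every $\epsilon_0$-slow motion there are probability measures $\mu_T$ on $M_T$, $T\in\R$, with
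\[
\Big|\E_f\big[g(q(T),v(T))\big]-\int g\,d\mu_T\Big|\le Ce^{-\kappa(T-t_0)}\|f\|_\vartheta\|g\|_\vartheta
\]
for all $t_0\le T$, all probability densities $f\in\Ci^\vartheta(M_{t_0})$ and all $g\in\Ci^\vartheta(M_T)$.
\end{mainthm}

For a table at rest this is the exponential mixing theorem of \cite{BDL}. We do not use that theorem: the only result on billiards which enters the proof is the qualitative mixing of tables at rest.

A \emph{functional} on a time interval is a function of the restriction of the path $q(\cdot)$ to that interval. Paths are taken in $\R^2$ modulo $\Z^2$-translations, and Hölder norms of functionals refer to the uniform distance.

\begin{mainthm}[Decay of correlations]\label{thm:B}
In the setting of Theorem \ref{thm:A}, let $\Phi_1$ be a functional on $[t_0,T]$ and $\Phi_2$ a functional on $[T+L,T+L+\Delta]$, where $L,\Delta\ge0$. Then
\[
|\Cov_f(\Phi_1,\Phi_2)|\le Ce^{\Delta-\kappa L}\|f\|_\vartheta\|\Phi_1\|_\vartheta\|\Phi_2\|_\vartheta .
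\]
\end{mainthm}

Now let $\sigma$ be an invertible ergodic measure-preserving map of a probability space $(\Omega,\mathcal F,\mathbb P)$. Let $H_\omega$ be a measurable family of $\epsilon$-slow motions with $H_{\sigma\omega}(\cdot,t)=H_\omega(\cdot,t+1)$. Periodic and quasi-periodic motions are examples. Let $g_\omega(t,q,v)$ be a real measurable function, with uniformly bounded Hölder norm in $(q,v)\in\T^2\times\Sone$, such that $g_{\sigma\omega}(t,\cdot)=g_\omega(t+1,\cdot)$. Set
\[
(S_Tg)_\omega=\int_0^T\Big(g_\omega(t,q(t),v(t))-\int g_\omega(t,\cdot)\,d\mu_{\omega,t}\Big)dt .
\]

\begin{mainthm}[Central limit theorem]\label{thm:C}
Let $\epsilon$ be sufficiently small, depending only on $\mathbb K$. There is $V\ge0$ such that, for $\mathbb P$-almost every $\omega$ and every absolutely continuous distribution at time $0$, $(S_Tg)_\omega/\sqrt T$ converges in law to the centered normal distribution with variance $V$. If $g=a\cdot v$ with $a\in\R^2$, then $V\ge C^{-1}|a|^2$. Hence the centered displacement in $\R^2$, divided by $\sqrt T$, has a non-degenerate Gaussian limit.
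\end{mainthm}

\begin{rmk}
The constant $\epsilon_0$ comes from a compactness argument and is not explicit. A massive particle, whose speed changes at collisions, is not covered. We also do not address the large deviation and local limit theorems considered in \cite{CNW}.
\end{rmk}

In Section \ref{sec:abstract} we state an abstract theorem on loss of memory. Its hypotheses are verified for billiards in Section \ref{sec:verify}. The abstract theorem and Theorems \ref{thm:A}--\ref{thm:C} are proved in Section \ref{sec:proofs}. Appendix \ref{app} contains the elementary geometry of grazing lines.

\section{Loss of memory for abstract systems with a clock}\label{sec:abstract}

\subsection{The abstract setting}

Let $\hat X$ be a disjoint union of $I$ copies of $\Sone\times\R^2$, with coordinates $(\theta,u,z)$. A \emph{system with a clock} consists of an open set $X\subset\hat X$, Borel maps $F:X\to X$ and $t:X\to\R$, a number $\epsilon\ge0$, and a \emph{strong norm} $\|\cdot\|\in[0,\infty]$ on finite signed measures on $X$.

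For a finite signed measure $\nu$ on $\hat X$, the transfer operator is $\cL\nu=F_*(1_X\nu)$. We identify functions with densities. We write $\|\nu\|_{L^1}$ for the total variation and define the \emph{weak norm}
\[
|\nu|=\sup\{\nu(\phi):\ \sup|\phi|\le1,\ \operatorname{Lip}\phi\le1\}.
\]
Let $M_\eta$ be convolution in $(\theta,u,z)$ with a fixed smooth radial probability kernel, rescaled to have support in the ball of radius $\eta$. Let $N_\eta$ be the analogous convolution in the variable $z$ alone. Then
\begin{equation}\label{eq:moll}
\|M_\eta\nu\|_{L^1}\le C\eta^{-1}|\nu|\qquad(0<\eta\le1).
\end{equation}
We write $\nu\sim\nu'$ if two measures on $X$ give the same integral to every bounded $F$-invariant Borel function. For example, $\nu\sim\cL\nu$.

We consider a family of such systems. The constants $C_0\ge1$ and $\lambda,\beta\in(0,1)$ below must be the same for the whole family.

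\begin{dfn}[Admissibility]
The family is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] On $X$ we have $|u|,|z+t|\le C_0$ and $C_0^{-1}\le t\circ F-t\le C_0$. Moreover,
\[
\|\nu\|_{L^1}\le C_0\|\nu\|,\qquad\|\cL^n\nu\|\le C_0\|\nu\|,\qquad\|\cL f\|_{L^2}\le e^{C_0\epsilon}\|f\|_{L^2},
\]
and each set $\{|t-T|\le1\}$ carries a probability measure of strong norm at most $C_0$.
\item[(A2)] For $\eta\le C_0^{-1}$ there is a set whose $2\eta$-neighborhood lies in $X$ and whose indicator $\chi_\eta$ satisfies
\[
\|(1-\chi_\eta)\cL\nu\|_{L^1}\le C_0\eta^{2/3}\|\nu\|,\qquad\|M_\eta\chi_\eta\cL\nu\|+\|N_\eta\chi_\eta\cL\nu\|\le C_0\|\nu\| .
\]
\item[(LY)] If $f\in\Ci^1(\hat X)$ vanishes outside $X$, then for $n\ge0$,
\[
\|\cL^nf\|\le C_0\lambda^n\|\nabla f\|_{L^1}+C_0\|f\|_{L^1}.
\]
\end{itemize}
\end{dfn}

\begin{dfn}[Neutrality condition]
Condition (N) holds if, for $\|\nu\|\le1$ and $n\ge0$,
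\[
|\cL^n\nu|\le C_0(n+1)e^{C_0\epsilon n}|\nu|^{1/16}.
\]
\end{dfn}

\begin{dfn}[Uncertainty condition]
Condition (U) holds if, whenever $\eta\le h\le C_0^{-1}$ and $m\ge C_0\log(1/\eta)$, there is a linear operator $K_h$ on finite signed measures with the following properties. It moves supports by at most $1$, has norm at most $2$ in total variation and at most $C_0h^\beta$ on $L^2$, and
\begin{align}
\|M_\eta\cL^m(N_h-M_{h^2}N_h)\cL^m\nu\|_{L^1}&\le C_0h^\beta\|\nu\|,\label{eq:U1}\\
\|M_\eta\cL^m(N_{h/2}-N_h-K_h)\cL^m\nu\|_{L^1}&\le C_0h^\beta\|\nu\|.\label{eq:U2}
\end{align}
\end{dfn}

\begin{dfn}[Fixed-scale mixing condition]
Condition (M) holds if for each small $\delta>0$ there are $N,\epsilon_1>0$ such that the following is true when $\epsilon\le\epsilon_1$. If $\nu(X)=0$, $\|\nu\|\le1$ and $\nu$ is carried by $\{t\le T\}$, then $\nu\sim\nu_0$ for some $\nu_0$ carried by $\{T-C_0\le t\le T+N\}$ with $\|\nu_0\|\le C_0$ and $|\nu_0|\le C_0\delta$.
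\end{dfn}

\subsection{Loss of memory}

An $F$-invariant Borel function $\Phi$ is an \emph{observable at time $T$ of size $G$} if $|\Phi|\le G$ and
\begin{equation}\label{eq:obs}
|\nu(\Phi)|\le G(L+1)e^{C_0\epsilon L}|\nu|^{1/16}
\end{equation}
whenever $L\ge0$, $\|\nu\|\le1$ and $\nu$ is carried by $\{T-L\le t\le T\}$.

\begin{thm}\label{thm:abstract}
Let an admissible family satisfy $\mathrm{(N)}$, $\mathrm{(U)}$ and $\mathrm{(M)}$. Then there are $\epsilon_0,\kappa,C>0$ such that, if $\epsilon\le\epsilon_0$,
\[
|\nu(\Phi)|\le CGe^{-\kappa L}\|\nu\|
\]
for every observable $\Phi$ at time $T$ of size $G$, every $L\ge0$, and every $\nu$ of total mass zero carried by $\{t\le T-L\}$.
\end{thm}

\subsection{The iteration over scales}

We explain how the conditions fit together. Let $\nu$ have bounded strong norm and weak norm $\delta$. We evolve it for a time $O(\log(1/\delta))$ and mollify it a bounded number of times at scale $\delta^3$. The mollification errors have weak norm $O(\delta^2)$. By (N) and \eqref{eq:U1}, the low frequencies in $z$ of the mollified measure are negligible. By \eqref{eq:U2}, its high frequencies are contracted in $L^2$ by a power of $\delta$, up to an error which is small in $L^1$. Boundedly many such contractions compensate for the $L^2$ norm of the mollifier. Thus we pass from $\delta$ to $\delta^2$ in time $O(\log(1/\delta))$, at the cost of a remainder of strong norm $\delta^\gamma$. Condition (M) starts this iteration, and the remainders produce a renewal inequality with exponential tails.

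The verification for billiards draws on several known ideas. The strong norm is a bounded variation version, in the spirit of \cite{Ry}, of the standard pairs and growth lemma of \cite{CD,CM}. Cancellation at high neutral frequencies goes back to Dolgopyat \cite{Do}, and its derivation from a contact form to Liverani \cite{Li}; see \cite{FT} for the semiclassical point of view behind (U). Cumulants are used in Theorem \ref{thm:C} as in \cite{BG}.

\subsection{Application to billiards with moving scatterers}

\begin{thm}\label{thm:verify}
For $\epsilon$ sufficiently small, the collision maps of $\epsilon$-slow motions, with the collision time as clock, form an admissible family satisfying $\mathrm{(N)}$, $\mathrm{(U)}$ and $\mathrm{(M)}$. Every Lipschitz functional $\Phi$ on $[T,T+\Delta]$ is an observable at time $T$ of size $Ce^\Delta\|\Phi\|_1$.
\end{thm}

\section{Hypothesis verification}\label{sec:verify}

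This section is devoted to the proof of Theorem \ref{thm:verify}.

\subsection*{Notation}
The parameter $\epsilon$ is small in terms of $\mathbb K$. Constants $C$, implied constants and smallness thresholds depend only on $\mathbb K$. We write $v^\perp$ for the rotation of $v$ by $\pi/2$, and $\var\rho$ for the total variation of a function on an interval after extension by zero. Restricting $\rho$ to a subinterval does not increase $\var\rho$.

\subsection{Preliminaries}

A point $x=(\theta,u,z)$ represents the \emph{line} $q_x(t)=(z+t)v+uv^\perp$, where $v=e(\theta)$. If a line varies together with a marked point $(q,t)$ on it, then
\begin{equation}\label{eq:dq}
dq=(\alpha+dt)v+\xi v^\perp,\qquad\alpha=dz-u\,d\theta,\qquad\xi=du+(z+t)d\theta .
\end{equation}
Vectors in $\ker\alpha$, and curves tangent to it, are called \emph{horizontal}. A horizontal direction has \emph{slope} $du/d\theta$ and \emph{focal time} $s=-z-du/d\theta$, so that $\xi=(t-s)d\theta$.

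Let $X\subset\hat X$ consist, in the $i$th copy, of the lines which are in the interior of $B_i$ at some time. Such a line enters $B_i$ exactly once, with $c>0$ (Appendix \ref{app}). From now on $t,\psi,w,c,D$ and $\varphi=\psi-\theta$ are the functions on $X$ which describe this collision. Note that $c=w-\cos\varphi$, that $c\to0$ at $\partial X$, and that $u$ and $z+t$ are bounded.

To define $F(x)$, reflect $x$, find the next scatterer whose interior it meets, and translate that scatterer back to one of the $B_i$. By time reversal, $F$ is a bijection. There are constants with $0<\tau_{\min}\le t\circ F-t\le\tau_{\max}$ and $\tau_{\min}\le1$. Each $x$ determines a trajectory for all times, so functionals are $F$-invariant functions on $X$.

Let $d(x)$ be the supremum of those $r\in[0,1]$ for which the open ball of radius $r$ about $x$ lies in $X\cap\{c\ge r\}$ and the next scatterer is constant on it. On this ball $F$ is a $\Ci^2$ diffeomorphism onto its image.

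\begin{lem}\label{lem:mirror}
We have $F^*\alpha=D^{-1}\alpha$. On horizontal vectors, reflection acts by
\begin{equation}\label{eq:mirror}
\xi^+=-\xi,\qquad D\,d\theta^+=-(d\theta+\Gamma\xi/c),
\end{equation}
where $\Gamma=2\mathcal K+O(\epsilon)$ and $\mathcal K$ is the curvature at the collision point. The gradients of $t,\psi,c,D,\Gamma$, and the norms of $dF$ and $(dF)^{-1}$, are at most $C/c$.
\end{lem}

\begin{proof}
The collision point is $q=H\nn+H_\psi\nn^\perp$, so
\[
dq=w\,dt\,\nn+(\mathcal K^{-1}d\psi+H_{\psi t}\,dt)\nn^\perp .
\]
Comparison with \eqref{eq:dq} gives $c\,dt=\cos\varphi\,\alpha+\sin\varphi\,\xi$. Hence $dt,d\psi=O(1/c)$, and $dF=O(1/c)$. The bound for the inverse follows by time reversal, since the outgoing relative normal speed is $c/D$. Put $b=2c/(1-w^2)$. The law \eqref{eq:law} says that
\[
D(v^+,1)=(v,1)+b(\nn,w).
\]
Pair this identity with $(dq,-dt)$. Since $\alpha=v\cdot dq-dt$ and $\nn\cdot dq=w\,dt$, we get $D\alpha^+=\alpha$. Spatial translations preserve $\alpha$, $\theta$ and $\xi$.

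On a horizontal vector, with $P=1-w\cos\varphi+H_{\psi t}\sin\varphi$,
\begin{equation}\label{eq:hor}
dt=\frac\xi c\sin\varphi,\qquad dq=\frac\xi c(wv^\perp-\nn^\perp),\qquad d\psi=-\frac\xi c\,\mathcal KP .
\end{equation}
Therefore $D\xi^+=(v^\perp+b\nn^\perp)\cdot dq=-D\xi$. Differentiating the reflection law and pairing with $(dq,-dt)$ gives
\[
D\xi^+d\theta^+=\xi\,d\theta+b(\mathcal K^{-1}d\psi^2-H_{tt}\,dt^2).
\]
This is \eqref{eq:mirror} with $\Gamma=2(\mathcal KP^2-H_{tt}\sin^2\varphi)/(1-w^2)$. Finally, $c,D,\Gamma$ have bounded $\Ci^1$ norms as functions of $(\psi,t,\theta)$.
\end{proof}

In particular $|\nabla c^2|\le C$. So the ball of radius $c(x)^2/C$ about $x$ lies in $X$, and $c$ is comparable to $c(x)$ on it.

For a horizontal direction put $R=t-s$. Let $s^+$ be the focal time after reflection and $R^+=t-s^+$. Then \eqref{eq:mirror} reads
\begin{equation}\label{eq:R}
D/R^+=1/R+\Gamma/c .
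\end{equation}
Let $R_0=\tau_{\min}/2$, and let $R_1$ be a large constant. A direction is \emph{unstable} if $R\in[R_0,2R_1]$. By \eqref{eq:R}, its image has $R\in[2R_0,R_1]$. Its expansion factor is
\[
J=|d\theta^+/d\theta|=(c+\Gamma R)/(Dc),
\]
which is comparable to $1/c$, and $\partial_ss^+=1/(DJ^2)$. Regard $J$ and $s^+$ as functions of $(x,s)$. There is $\lambda_0<1$ such that, for $R\in[R_0/2,3R_1]$,
\begin{equation}\label{eq:unst}
\begin{gathered}
\max\{J^{-1},(DJ)^{-1},|\partial_ss^+|\}\le\lambda_0,\\
|\nabla_xs^+|+|\nabla_xJ^{-1}|\le C/c,\qquad|\partial_s\log J|\le C .
\end{gathered}
\end{equation}

A direction is \emph{stable} if $-c/\Gamma\le R<0$. If the direction at $Fx$ is stable or is $\partial_u$, then $R^+\le-\tau_{\min}$ or $R^+=\infty$, so its preimage at $x$ is stable. When both directions are stable, \eqref{eq:R} gives, after increasing $\lambda_0$,
\begin{equation}\label{eq:st}
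|d\theta^+/d\theta|\le\lambda_0,\qquad|\partial s/\partial s^+|\le\lambda_0,\qquad|\nabla_xs|\le C/c,
\end{equation}
where $s$ is now a function of $(x,s^+)$. Stable and unstable slopes are bounded, and at a given point they differ by at least $R_0$.

A \emph{front} is a horizontal curve $\theta\mapsto(\theta,S'(\theta),S(\theta))$ in $X$, with $S\in\Ci^3$, unstable tangents and $|ds/d\theta|\le L_*$. It is \emph{proper} if $R\in[2R_0,R_1]$. By \eqref{eq:unst}, the reflected curve satisfies $|ds^+/d\theta^+|\le C+\lambda_0L_*$, with $C$ independent of $L_*$. We fix $L_*$ so that this is at most $L_*$. The smooth pieces of the image of a front are then proper fronts. Lengths on fronts are measured by $d\theta$.

\begin{lem}\label{lem:front}
A front has length less than $4$. For small $\eta$ and all $T$, its subsets $\{c\ge\eta\}$ and $\{t\le T\}$ have at most three components, and
\begin{equation}\label{eq:front}
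\begin{gathered}
\Leb\{c\le\eta\}\le C\eta^2,\qquad\Leb\{|t-T|\le\eta\}\le C\eta^{1/2},\\
\int_Ec^{-1}d\theta\le C(\Leb E)^{1/2}\quad\text{for every Borel set }E.
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:hor}, $-d\varphi/d\theta=1+R\mathcal KP/c\ge1$. Since $\cos\varphi<w$, the angle $\varphi$ moves monotonically in an arc of length $\pi+O(\epsilon)$ centered at $\pi$. This bounds the length. The set $\{|\sin\varphi|\ge1/2\}$ has at most two components and contains $\{c\le1/2\}$. On it, $dc=dw+\sin\varphi\,d\varphi$ and $dw=O(\epsilon/c)\,d\theta$ give $|d(c^2)/d\theta|\ge C^{-1}$. This proves the assertions about $c$; the integral bound follows from the bound on the distribution function. Finally, $dt/d\theta=R\sin\varphi/c$ changes sign at most once. It has modulus at least $\eta^{1/2}/C$ outside an interval of length $C\eta^{1/2}$.
\end{proof}

In particular, the reflection of a front has bounded length. A \emph{beam} is a horizontal curve of half-lines of one of two kinds: the reflection of a front, or the outer normals issuing at a time $t_0$ from an arc of a unit circle which is disjoint from the scatterers. In the second case $s=t_0-1$. The next lemma is proved in Appendix \ref{app}.

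\begin{lem}\label{lem:cut}
Up to finitely many points, an interval of small length $\ell$ in a beam splits into at most $C$ intervals on which the next scatterer is constant. On all but at most one of them, the next collision has $c\le C\ell^{1/2}$. Moreover, on every front,
\begin{equation}\label{eq:d}
\Leb\{d\le\eta\}\le C\eta^{1/2}.
\end{equation}
\end{lem}

\subsection{Conditions (A1), (A2) and (LY)}

A \emph{pair} $(W,\rho)$ is a front with a signed density $\rho\,d\theta$ of bounded variation. A \emph{representation} of $\nu$ expresses it as an integral $\int(W_a,\rho_a)\,dP(a)$ of pairs over some measure space. The strong norm is
\[
\|\nu\|=\inf\int\var\rho_a\,dP(a),
\]
the infimum being over all representations.

\begin{lem}[Growth lemma]\label{lem:growth}
There is $\lambda\in(\lambda_0,1)$ such that, for $n\ge1$, $\cL^n(W,\rho)$ is represented by proper pairs $(W_i,\rho_i)$ with
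\begin{equation}\label{eq:growth}
\sum_i\var\rho_i\le C\lambda^n\var\rho+C\int|\rho|,\qquad\sum_i\int|\rho_i|=\int|\rho| .
\end{equation}
Furthermore,
\begin{equation}\label{eq:bad}
\int_{\{d\circ F^n\le\eta\}}|\rho|\le C\eta^{1/2}\var\rho,\qquad\int\prod_{j<n}\frac1{c\circ F^j}\,|\rho|\le C^n\var\rho .
\end{equation}
\end{lem}

\begin{proof}
The density on the reflected beam is $\rho/J$. Put $\var^+\rho=\var(\rho/J)$. By \eqref{eq:unst} and \eqref{eq:front}, the variation of $J^{-1}$ inside an interval of length $\ell$ is at most $C\ell^{1/2}$. In particular $\var^+\rho\le C\var\rho$.

Cut the beam by a grid of mesh $\ell$. Averaged over the position of the grid, this adds at most $2\ell^{-1}\int|\rho|$ to the variation. We include this average in all sums over pieces. Cut each grid interval again as in Lemma \ref{lem:cut}, and call the resulting pairs the children of $(W,\rho)$. Within one grid interval, the next factor $J^{-1}$ is at most $\lambda_0$ on one child and at most $C\ell^{1/2}$ on the others. Fix $\ell$ so small that $\lambda=\lambda_0+C\ell^{1/2}<1$. The children then satisfy
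\begin{equation}\label{eq:onestep}
\sum_i\var^+\rho_i\le\lambda\var^+\rho+C\int|\rho|,\qquad\sum_i\var\rho_i\le C\var^+\rho .
\end{equation}
Iteration gives \eqref{eq:growth}, and with \eqref{eq:d} the first bound in \eqref{eq:bad}. For the second, use $1/c\le CJ$. The integral of $\prod_{j<n}J\circ F^j$ over $W$ is the total length of the $n$th generation. This is at most $C^n$, since each front has boundedly many children.
\end{proof}

The bound on $\|\cL^n\nu\|$ in (A1) follows. The $L^2$ bound holds because $F$ is injective and multiplies the volume form $\alpha\wedge d\alpha$ by $D^{-2}=1+O(\epsilon)$.

For (LY), use a partition of unity in $z$ to assume that $f$ is supported where $|z-z_0|\le1$. As $z+t$ is bounded and $R_1$ is large, there is a constant $s$ with $t-s\in[1,R_1]$ on $\{f\ne0\}$. The horizontal vector field
\[
Y=\partial_\theta-(z+s)\partial_u+u\partial_z
\]
has focal time $s$, preserves volume and has $2\pi$-periodic orbits. Disintegrate $f$ along the components of these orbits in $\{f\ne0\}$. This gives a representation with total variation at most $\|Yf\|_{L^1}$ and total absolute mass $\|f\|_{L^1}$. Now \eqref{eq:growth} gives (LY). Applied to a bump function about a head-on collision at time $T$, (LY) gives the last part of (A1).

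For (A2), let $\chi_\eta$ be the indicator of $\{c\ge\eta^{1/3}\}$. The first bound follows from \eqref{eq:front}. Since its kernel is radial, $M_\eta$ is an average of push-forwards by the maps
\begin{equation}\label{eq:sym}
(\theta,u,z)\mapsto(\theta+a_0,\ u+a\cdot v^\perp,\ z+a\cdot v),\qquad|(a_0,a)|\le\eta .
\end{equation}
Such a map replaces $S$ by $S(\theta-a_0)+a\cdot e(\theta-a_0)$ and preserves focal times. A translation in $z$ adds a constant to the focal time. On $\{c\ge\eta^{1/3}\}$ both change $R$ by $O(\eta^{2/3})$, so they send proper fronts to fronts. This proves (A2). The same bounds hold with $\cL\nu$ replaced by any measure represented by proper pairs.

For $\nu$ carried by $\{t\le T\}$, the distribution of the first collision after time $T$ is
\[
\Pi_T\nu=\sum_{n\ge1}1_{\{t\circ F^{-1}\le T<t\}}\cL^n\nu ,
\]
and $\Pi_T\nu\sim\nu$.

\begin{lem}\label{lem:transport}
The measure $\Pi_T\nu$ has a representation by proper pairs, which are subarcs of descendants of pairs of $\nu$, with total variation at most $C\|\nu\|$.
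\end{lem}

\begin{proof}
The oscillation of $t$ on a front is bounded. Give a front $W$ the weight $e^{-b|\inf_Wt-T|}$, where $b>0$ is small. Let $y_n$ be the weighted sum of $\var^+$ over the $n$th generation of a pair $(W,\rho)$. By \eqref{eq:onestep},
\[
y_{n+1}\le\lambda e^{Cb}y_n+C\int e^{-b|t\circ F^n-T|}|\rho| .
\]
Fix $b$ with $\lambda e^{Cb}<1$. Collision times are $\tau_{\min}$-separated, so $\sum_ny_n\le C\var\rho$. A piece which contributes to $\Pi_T\nu$ has a parent of weight at least $C^{-1}$. By Lemma \ref{lem:front}, the indicator selects boundedly many intervals on it. The second bound in \eqref{eq:onestep} finishes the proof.
\end{proof}

\subsection{Condition (N)}

We begin with two comparison lemmas, which will also be used for (U).

\begin{lem}\label{lem:dist}
Suppose that $|F^jx-F^jy|\le\ell_j\le d(F^jx)^4$ for $0\le j\le m$, with all $\ell_j$ small. Take an unstable direction at $x$ and a horizontal direction at $y$ whose focal times differ by $O(\ell_0)$. Then the successive expansion and Doppler factors of the two directions satisfy
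\[
\sum_{j<m}\Big(\Big|\log\frac{J_j}{\tilde J_j}\Big|+\Big|\log\frac{D_j}{\tilde D_j}\Big|\Big)\le C\sum_{j\le m}\ell_j^{1/2}.
\]
\end{lem}

\begin{proof}
On the segment from $F^jx$ to $F^jy$ we have $c\ge\ell_j^{1/4}$. By \eqref{eq:unst} and induction,
\[
|s_{j+1}-\tilde s_{j+1}|\le\lambda_0|s_j-\tilde s_j|+C\ell_j^{3/4},
\]
and $R$ stays in the range where \eqref{eq:unst} applies. Since $|\nabla_x\log J|\le C/c^2$, the $j$th term of the sum is at most $C\ell_j^{1/2}+C|s_j-\tilde s_j|$.
\end{proof}

\begin{lem}\label{lem:match}
Let $E\subset\R^k$ be a Borel set. Let $\Psi:E\to\R^k$ be injective and locally the restriction of a diffeomorphism. Suppose that $|\phi_1|,|\phi_2|\le1$, and that $|\operatorname{Jac}\Psi-1|$ and $|\phi_1-\phi_2\circ\Psi|$ are at most $a\le1$ on $E$. Then for $f\in L^1(\R^k)$,
\[
\Big|\int f(\phi_1-\phi_2)\Big|\le C\Big(a\int|f|+\int_{E^c}|f|+\int_E|f\circ\Psi-f|\Big).
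\]
\end{lem}

\begin{proof}
By a change of variables, the right-hand side bounds both $|\int_Ef\phi_1-\int_{\Psi E}f\phi_2|$ and $|\int_E|f|-\int_{\Psi E}|f||$. Hence it also bounds $\int_{(\Psi E)^c}|f|$.
\end{proof}

\begin{prop}\label{prop:N}
Let $|\Phi|\le1$ on $X$. Suppose that $|\Phi(x)-\Phi(y)|\le\ell^{1/2}$ whenever $\ell$ is small and $|F^jx-F^jy|\le\ell\le d(F^jx)^4$ for $0\le j\le m$. Then
\[
|\nu(\Phi)|\le C(m+1)e^{C\epsilon m}|\nu|^{1/16}\qquad(\|\nu\|\le1).
\]
\end{prop}

\begin{proof}
Extend $\Phi$ by zero. Put $\eta=|\nu|^{1/2}$ and $\ell=C_1\eta e^{C_1\epsilon m}$, with $C_1$ large. We may assume that $(m+1)\ell^{1/8}$ is small. By \eqref{eq:moll}, $|(M_\eta\nu)(\Phi)|\le C\eta$. So it suffices to prove that the integrals of $\Phi$ over a pair $(W,\rho)$ and over its image under \eqref{eq:sym} differ by at most $C(m+1)\ell^{1/8}\var\rho$.

Let $W_\tau$, $0\le\tau\le1$, be the image of $W$ under \eqref{eq:sym} with parameters $(\tau a_0,\tau a)$. Let $E$ consist of the points $x\in W$ which are at distance at least $C\ell$ from the ends and satisfy $d(F^jx)\ge\ell^{1/4}$ for $j\le m$. By \eqref{eq:d} and \eqref{eq:bad}, its complement has absolute mass at most $C(m+1)\ell^{1/8}\var\rho$.

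Starting from $x\in E$, follow the path $x_\tau\in W_\tau$ on which $\theta\circ F^m$ is constant, as long as $|F^jx_\tau-F^jx|\le\ell$ for all $j\le m$. Near $F^jx_\tau$, the curve $F^jW_\tau$ is given by a function $S_j(\theta,\tau)$. Dots denote $\tau$-derivatives, and $\theta_j=\theta(F^jx_\tau)$. The velocity of $F^jx_\tau$ is
\[
\dot\theta_j\,(1,S_j'',S_j')+(0,\dot S_j',\dot S_j),
\]
and $\alpha$ takes the value $\dot S_j$ on it. By Lemma \ref{lem:mirror}, $\dot S_{j+1}=D^{-1}\dot S_j$ at corresponding points of the two curves. Differentiating this identity along the curves, and using \eqref{eq:unst} and $cJ\ge C^{-1}$, gives
\[
|\dot S_{j+1}'|\le\lambda_0|\dot S_j'|+C|\dot S_j| .
\]
Thus $|\dot S_j|+|\dot S_j'|\le C\eta e^{C\epsilon m}$. Next, $\dot\theta_{j+1}=-J\dot\theta_j+O(\eta e^{C\epsilon m}/c)$, so
\[
|\dot\theta_j|\le\lambda_0|\dot\theta_{j+1}|+C\eta e^{C\epsilon m},\qquad\dot\theta_m=0 .
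\]
All velocities are therefore at most $\ell/2$, and the path continues to $\tau=1$.

Let $\Psi(x)\in W$ be the preimage of $x_1$ under \eqref{eq:sym}. Level curves of $\theta\circ F^m$ in the $(\theta,\tau)$-plane do not merge, so $\Psi$ is injective. It moves points by $O(\ell)$. By Lemma \ref{lem:dist},
\[
\Psi'=\prod_{j<m}J_j/\tilde J_j=1+O((m+1)\ell^{1/2}).
\]
Since $\int_E|\rho\circ\Psi-\rho|\le C\ell\var\rho$, Lemma \ref{lem:match} gives the required bound.
\end{proof}

Taking $\Phi=\phi\circ F^m$, with $\phi$ Lipschitz, proves (N). Next let $\Phi$ be a functional on $[T,T+\Delta]$ with $\|\Phi\|_1\le1$, and let $\nu$ be carried by $\{T-L\le t\le T\}$. Multiply $\Phi$ by a Lipschitz cutoff in $z$ which equals $1$ on this set and vanishes at distance $1$ from it. For orbits as in Proposition \ref{prop:N}, the collision times and points differ by $O(\ell^{3/4})$, and hence so do the paths. The proposition applies with $m\le C(L+\Delta+1)$ and gives \eqref{eq:obs} with $G=Ce^\Delta$.

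\subsection{Condition (U)}

Fix $\eta$ and $m$ as in (U), with $C_0$ so large that $\lambda^m\le\eta$. By duality, it suffices to test against the functions
\[
\phi=(M_\eta\phi_0)\circ F^m,\qquad|\phi_0|\le1,
\]
extended by zero outside $X$. On the open set where $F^m$ is smooth, call the level curves of $(\theta,z)\circ F^m$ \emph{leaves}. They are horizontal and have stable tangents.

A pair $(W,\rho)$ and a $\Ci^1$ kernel $k$ supported in $[-h,h]$, with $|k|\le C/h$ and $|k'|\le C/h^2$, define a \emph{ribbon}. This is the measure $\rho(\theta)k(\zeta)\,d\theta\,d\zeta$ on the surface
\[
\Sigma=\{(\theta,S'(\theta),S(\theta)+\zeta)\}.
\]

\begin{lem}\label{lem:ribbon}
Let $W$ be proper, $r$ small and $h\le r^{1/2}$. Let
\[
G(\theta,u,z)=(\theta+a_1,\ u+a_2,\ z+a_3+a_4u),\qquad a_i=O(r).
\]
There are a set $E\subset\Sigma\cap\{\rho k\ne0\}$ and a map $\Psi:E\to\Sigma$, moving points by $O(r)$, such that $x$ and $G\Psi x$ are joined by a leaf of length $O(r)$, and
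\[
\Big|\iint\rho k\,(\phi-\phi\circ G)\Big|\le Cr^{1/10}\var\rho+\frac Ch\sup_E|\zeta\circ\Psi-\zeta|\int|\rho| .
\]
\end{lem}

\begin{proof}
Discard those $\theta$ which are within $Cr$ of the ends of $W$ or at which $c<h^{1/3}$. The translates of the remaining arcs by $|\zeta|\le h$ are fronts. Let $E$ consist of the points $x$ on these translates at which $\rho k\neq0$ and
\[
d(F^jx)\ge(r\lambda^j)^{1/5}\qquad(0\le j\le m).
\]
By \eqref{eq:front}, \eqref{eq:d} and \eqref{eq:bad}, $\iint_{E^c}|\rho k|\le Cr^{1/10}\var\rho$.

Follow the leaf through $x\in E$ for a length $O(r)$. By \eqref{eq:st}, its $j$th image has length $O(r\lambda^j)$. For $j=m$ we use here that $|du|=|\xi|$ when $d\theta=0$, and that $|\xi^+|=|\xi|$. These lengths are much smaller than $d(F^jx)^4$. So the leaf meets no singularity and does extend to that length. It is a horizontal graph $z=U(\theta)$, and $S''-U''\ge R_0/2$ for all arguments within $O(r)$ of $\theta(x)$. Hence the equation
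\[
S'(\theta')+a_2=U'(\theta'+a_1)
\]
has a unique solution $\theta'=\theta(x)+O(r)$. This gives the intersection $G\Psi x$ of the leaf with $G\Sigma$. The same transversality shows that a leaf of length $O(r)$ through $x$ meets $\Sigma$ only once. So $\Psi$ is injective, and it is locally the restriction of a diffeomorphism.

The map $G:\Sigma\to G\Sigma$ preserves the area form $d\theta\wedge dz=d\theta\wedge\alpha$. On either surface, the Jacobian of $(\theta,z)\circ F^m$ is $\prod_{j<m}J_j/D_j$, computed for the horizontal direction tangent to that surface. To see this, evaluate $(F^m)^*(d\theta\wedge\alpha)$ on that direction and on $\partial_z$. The slopes at $x$ and $G\Psi x$ are $S''(\theta)$ and $S''(\theta')$, which differ by $O(r)$. Lemma \ref{lem:dist}, with $\ell_j=Cr\lambda^j$, gives $\operatorname{Jac}\Psi=1+O(r^{1/2})$.

Finally, $|\phi(x)-\phi(G\Psi x)|\le Cr\lambda^m/\eta\le Cr$, and
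\[
\iint_E|(\rho k)\circ\Psi-\rho k|\le Cr\var\rho+\frac Ch\sup_E|\zeta\circ\Psi-\zeta|\int|\rho| .
\]
Now apply Lemma \ref{lem:match}.
\end{proof}

The measure $N_h\cL^m\nu$ is an integral of ribbons, and $M_{h^2}$ is an average of translations. Lemma \ref{lem:ribbon} with $r=h^2$ therefore proves \eqref{eq:U1}, for any $\beta\le1/5$. For \eqref{eq:U2} we need the stable and unstable slopes to be almost constant on most small balls.

\begin{lem}\label{lem:slopes}
There is $\beta_0\in(0,1)$ with the following property. For small $\ell\ge\eta$ there is a set of \emph{good} points $x\in X$, each with bounded numbers $a^u,a^s$ satisfying $a^u-a^s\ge R_0$, such that:
\begin{enumerate}
\item within distance $3\ell$ of a good point, $m$th images of fronts have slope $a^u+O(\ell^{\beta_0})$, and leaves have slope $a^s+O(\ell^{\beta_0})$;
\item for every pair $(W,\rho)$, the points whose $m$th image is not good have absolute mass at most $C\ell^{\beta_0}\var\rho$.
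\end{enumerate}
\end{lem}

\begin{proof}
Let $n=\lfloor\beta_1\log(1/\ell)\rfloor<m$, with $\beta_1$ a small constant. Call $x$ good if
\[
\min_{|j|\le n}d(F^jx)\ge\ell^{1/8},\qquad\prod_{|j|\le n}c(F^jx)^{-1}\le\ell^{-1/8}.
\]
By Lemma \ref{lem:growth}, applied at generation $m-n$, and Markov's inequality, the mass in (2) is at most $C(n\ell^{1/16}+C^n\ell^{1/8})\var\rho$. This proves (2) if $\beta_1$ is small.

Let $x$ be good and $|y-x|\le3\ell$. By induction on $|j|\le n$, Lemma \ref{lem:mirror} gives
\[
|F^jy-F^jx|\le C^n\ell^{7/8}\le\ell^{3/4}.
\]
For negative $j$ we use that $F$ is injective, and that the image of the ball of radius $d(x')^2/C$ about any $x'$ contains the ball of radius $d(x')^3/C'$ about $Fx'$.

Let $a^u$ be the slope of the image of an unstable direction at $F^{-n}x$, and $a^s$ the slope of the preimage of a stable direction at $F^nx$. Iterate \eqref{eq:unst} forwards from time $-n$, and \eqref{eq:st} backwards from time $n$. The focal times at $y$ in (1) then differ from the chosen ones at $x$ by $O(\lambda_0^n+\ell^{5/8})$. This proves (1).
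\end{proof}

Given $h$, define $\ell$ and $r$ by
\[
r=\ell^{20},\qquad h=r^2\ell^{\beta_0/2}.
\]
Take a partition of unity $\{\chi_Q\}$ on $\hat X$ subordinate to a cubic grid, with supports of diameter at most $\ell$ and Lipschitz constants $O(1/\ell)$. Call $Q$ good if the support of $\chi_Q$ contains a good point, and attach to $Q$ the slopes $a^u,a^s$ of one such point.

The horizontal vector field $Y_a=\partial_\theta+a\partial_u+u\partial_z$ has the volume-preserving flow
\[
e^{bY_a}(\theta,u,z)=(\theta+b,\ u+ab,\ z+ub+ab^2/2).
\]
Let $k_0$ be a smooth probability density on $[-1,1]$, and put $A_a=\int k_0(b)(e^{rbY_a})_*\,db$. Define
\[
K_h=\sum_{Q\text{ good}}A_{a^s}A_{a^u}(N_{h/2}-N_h)\chi_Q .
\]
This operator moves supports by $O(r)$ and has norm at most $2$ in total variation.

\begin{lem}\label{lem:L2}
We have $\|K_h\|_{L^2\to L^2}\le C(h/r^2)^{1/2}=C\ell^{\beta_0/4}$.
\end{lem}

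\begin{proof}
Take the Fourier transform in $z$, with dual variable $y\ne0$. We have $[Y_{a^u},Y_{a^s}]=(a^u-a^s)\partial_z$, and $\partial_z$ commutes with both fields. So the two flows become unitary groups satisfying the Weyl relations with a constant $\hbar$, where $|\hbar|=(a^u-a^s)|y|\ge R_0|y|$. By the Stone--von Neumann theorem \cite[Chapter 1]{Fo}, such a pair is unitarily equivalent to a direct sum of copies of the translations and the multiplications by $e^{i\hbar bp}$ on $L^2(\R,dp)$. In that model $A_{a^s}A_{a^u}$ has, up to signs, the kernel
\[
\hat k_0(r\hbar p)\,r^{-1}k_0((p-p')/r).
\]
Its Hilbert--Schmidt norm is $C(r^2|\hbar|)^{-1/2}$. The multiplier of $N_{h/2}-N_h$ is at most $C\min\{1,h|y|\}\le C(h|y|)^{1/2}$. Hence $A_{a^s}A_{a^u}(N_{h/2}-N_h)$ has norm at most $C(h/r^2)^{1/2}$. The supports of the terms of $K_hf$ have bounded overlap, and $\sum_Q\|\chi_Qf\|_{L^2}^2\le\|f\|_{L^2}^2$.
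\end{proof}

\begin{proof}[Proof of \eqref{eq:U2}]
Represent $\cL^m\nu$ as in Lemma \ref{lem:growth}. By Lemma \ref{lem:slopes}(2), the indices $Q$ which are not good contribute $O(\ell^{\beta_0}\|\nu\|)$.

Let $Q$ be good and let $(W,\rho)$ be a pair of the representation. Then $(N_{h/2}-N_h)(W,\chi_Q\rho)$ is a ribbon. The operator $A_{a^s}A_{a^u}$ is an average of push-forwards by the maps
\[
G=e^{b_2Y_{a^s}}e^{b_1Y_{a^u}},\qquad|b_1|,|b_2|\le r,
\]
to which Lemma \ref{lem:ribbon} applies. We claim that
\begin{equation}\label{eq:area}
|\zeta\circ\Psi-\zeta|\le C\ell^{\beta_0}r^2\quad\text{on }E.
\end{equation}

Consider the following loop. From $x$, move horizontally in $\Sigma$ to the angle $\theta(\Psi x)$, and then in the $z$-direction to $\Psi x$. Follow $Y_{a^u}$ for time $b_1$ and $Y_{a^s}$ for time $b_2$. Return to $x$ along the leaf. Apart from the segment in the $z$-direction, the loop consists of four horizontal arcs. Therefore
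\[
\zeta(\Psi x)-\zeta(x)=-\oint(u-u(x))\,d\theta .
\]
Project the loop to the $(\theta,u)$-plane, with $x$ as origin. It has length $O(r)$. By Lemma \ref{lem:slopes}(1), the first two arcs are within $O(\ell^{\beta_0}r)$ of the line $u=a^u\theta$. The last two are within the same distance of the line $u=a^s\theta$. The point where the second and third arcs meet is close to both lines, so its coordinate $\theta_*$ is $O(\ell^{\beta_0}r)$. The integral equals $\frac12(a^u-a^s)\theta_*^2+O(\ell^{\beta_0}r^2)$, which proves \eqref{eq:area}.

We have $\sum_Q\var(\chi_Q\rho)\le C\ell^{-1}\var\rho$ and $\sum_Q\int\chi_Q|\rho|\le\int|\rho|$. Summing the bounds of Lemma \ref{lem:ribbon}, we find that the left-hand side of \eqref{eq:U2} is at most
\[
C\big(\ell^{\beta_0}+r^{1/10}\ell^{-1}+\ell^{\beta_0}r^2h^{-1}\big)\|\nu\|\le C\ell^{\beta_0/2}\|\nu\| .
\]
Since $\ell\le h^{1/41}$, this and Lemma \ref{lem:L2} prove (U) with $\beta=\beta_0/164$.
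\end{proof}

\subsection{Condition (M)}

We use Sinai's theorem that the billiard flow of a table at rest is mixing with respect to Lebesgue measure; see \cite{Si} and \cite[Chapter 6]{CM}.

By a time translation, assume that $T=0$. Given $\delta$ and $\nu$ as in (M), put $\eta=\delta^{3/2}$ and $f=M_\eta\chi_\eta\Pi_0\nu$. For $N'\ge\tau_{\max}+1$, set
\[
\nu_0=(\Pi_0\nu-f)+\Pi_{N'}f .
\]
Then $\nu_0\sim\nu$. By Lemma \ref{lem:transport} and the proof of (A2),
\[
\|\nu_0\|\le C,\qquad|\Pi_0\nu-f|\le C\delta,\qquad\Big|\int f\Big|\le C\delta,
\]
with $C$ independent of $\delta$ and $N'$. It remains to find $N$ and $\epsilon_1$ such that, for $\epsilon\le\epsilon_1$, some $N'\le N-\tau_{\max}$ satisfies
\begin{equation}\label{eq:M}
|\Pi_{N'}f|\le\Big|\int f\Big|+\delta .
\end{equation}

Suppose that this fails. Then there are motions with $\epsilon_k\to0$, and functions $f_k$ as above, which violate \eqref{eq:M} for all $N'\le k$. The $f_k$ are bounded in $\Ci^1$ and supported in a fixed compact set. Pass to a subsequence along which $f_k\to f$ uniformly, and the motions converge in $\Ci^2$ on bounded time intervals to a table at rest in $\mathbb K$.

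Let $\iota_T:M_T\to X$ send a state to its next collision. This map is injective and volume-preserving up to null sets. For the table at rest, $\Pi_{N'}f$ is the image under $\iota_{N'}$ of a fixed bounded density transported by the flow. Let $\phi$ run through the test functions of the weak norm. The functions $\phi\circ\iota_{N'}$ form a family which does not depend on $N'$ and is precompact in $L^1$. By mixing, \eqref{eq:M} holds for the limit, with $\delta/2$ in place of $\delta$, for some $N'$.

Fix this $N'$. Almost every trajectory of the limit table has no tangency, and no collision at time $N'$. Along such a trajectory, the first collision after time $N'$ for the $k$th motion converges to that for the limit table. By dominated convergence, $\Pi_{N'}f_k\to\Pi_{N'}f$ in the weak norm, which is a contradiction. This proves (M) and completes the proof of Theorem \ref{thm:verify}.

\section{Proofs of Theorems \ref{thm:abstract}, \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}\label{sec:proofs}

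\subsection{Squaring the weak norm}

In this subsection and the next, we work in the abstract setting of Section \ref{sec:abstract}.

\begin{prop}\label{prop:square}
There are $\gamma,A,C>0$ such that the following holds for all small $\epsilon$ and $\delta$. Let $\nu$ have mass zero and be carried by $\{T_1\le t\le T_2\}$, with $\|\nu\|\le1$ and $|\nu|\le\delta$. Then $\nu\sim\nu'+\mu$, where $\nu'$ and $\mu$ have mass zero, are carried by $\{T_1\le t\le T_2+A\log(1/\delta)\}$, and satisfy
\[
\|\nu'\|\le C,\qquad|\nu'|\le C\delta^2,\qquad\|\mu\|\le C\delta^\gamma .
\]
\end{prop}

\begin{proof}
Put $\gamma=\beta/200$, $k=\lceil3/\gamma\rceil$ and $\eta=\delta^3$. Choose $m=O(\log(1/\delta))$ with $m\ge C_0\log(1/\eta)$ and $\lambda^m\le\eta^2$. Starting from $f_0=\nu$, define for $0\le j\le k$
\[
g_j=\cL^mf_j,\qquad g_j'=\cL^mN_\eta\chi_\eta g_j,\qquad f_{j+1}=M_\eta\chi_\eta g_j' .
\]
Let $e_j=g_j-N_\eta\chi_\eta g_j$ and $e_j'=g_j'-f_{j+1}$. Since $k$ is fixed, (A1) and (A2) show that all these measures have strong norm at most $C$, and that $|e_j|+|e_j'|\le C\delta^2$. Moreover,
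\begin{equation}\label{eq:rec}
f_{j+1}=\cL^{2m}f_j-\cL^me_j-e_j' .
\end{equation}
Thus $\nu\sim\nu'+\mu$, where
\[
\nu'=\sum_{j\le k}(e_j+e_j'),\qquad\mu=\cL^mf_{k+1}.
\]
We shall prove that
\begin{equation}\label{eq:small}
\|f_{k+1}\|_{L^1}\le C\delta^\gamma .
\end{equation}

By \eqref{eq:rec}, $g_j$ is a sum of boundedly many measures $\cL^n\tilde\nu$ with $n\le(2k+1)m$, $\|\tilde\nu\|\le C$ and $|\tilde\nu|\le C\delta$. For small $\epsilon$, condition (N) gives $|g_j|\le C\delta^{1/20}$.

Choose $h_0=2^p\eta\in[\delta^{1/80},2\delta^{1/80})$ with $p$ an integer. Then
\[
N_\eta=N_{h_0}+\sum_h(N_{h/2}-N_h),\qquad h\in\{2\eta,4\eta,\dots,h_0\}.
\]
By \eqref{eq:moll}, $\|M_{h_0^2}N_{h_0}g_j\|_{L^1}\le C\delta^{1/40}$. Define
\[
\mathcal Q=M_\eta\cL^m\Big(\sum_hK_h\Big)\cL^m .
\]
Removing the two cutoffs $\chi_\eta$ from the definition of $f_{j+1}$ costs $O(\delta^2)$ in total variation. Since $\sum_hh^\beta\le C\delta^{5\gamma/2}$, the estimates \eqref{eq:U1} and \eqref{eq:U2} give
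\[
\|f_{j+1}-\mathcal Qf_j\|_{L^1}\le C\delta^{2\gamma}.
\]
By (A1) and (U), for small $\epsilon$ we also have
\[
\|\mathcal Q\|_{L^1\to L^1}\le C\log(1/\delta),\qquad\|\mathcal Q\|_{L^2\to L^2}\le Ce^{2C_0\epsilon m}\delta^{5\gamma/2}\le C\delta^{2\gamma}.
\]
Telescoping, we get
\[
\|f_{k+1}-\mathcal Q^kf_1\|_{L^1}\le C(\log(1/\delta))^k\delta^{2\gamma}\le C\delta^\gamma .
\]

The function $f_1$ is an integral of translates of the kernel of $M_\eta$, against a measure of bounded total variation. Each translate has $L^2$ norm $C\eta^{-3/2}$. Its image under $\mathcal Q^k$ has $L^2$ norm at most $C\delta^{2k\gamma-9/2}\le C\delta^{3/2}$. By (A1), this image is supported in a set of volume $O(m)$. Hence $\|\mathcal Q^kf_1\|_{L^1}\le C\delta$, and \eqref{eq:small} follows.

Since $\|\nabla f_{k+1}\|_{L^1}\le C/\eta$, condition (LY) now gives $\|\mu\|\le C\delta^\gamma$. The assertion about supports follows from (A1). Finally, the masses of $\nu'$ and $\mu$ are opposite, and their modulus is at most $|\nu'|\le C\delta^2$. Transferring a multiple of a probability measure from (A1) makes both masses zero and preserves the estimates.
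\end{proof}

\subsection{The renewal inequality}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
Assume that $G=1$. Let $a(L)$ be the supremum of $|\nu(\Phi)|$ over all $\nu$ of mass zero with $\|\nu\|\le1$ carried by $\{t\le T-L\}$. Then $a(L)\le C_0$.

Let $C_*$ exceed $C_0$ and the constant of Proposition \ref{prop:square}. Put $\delta_i=\delta_0^{2^i}$, and fix $\delta_0$ so small that the proposition applies and
\begin{equation}\label{eq:delta0}
\sum_{i\ge0}C_*^{i+2}\delta_i^{\gamma/2}\le\tfrac14 .
\end{equation}
Let $N$ and $\epsilon_1$ be given by (M) for $\delta_0$, and let $\epsilon\le\epsilon_1$. Set $L_i=N+A\log(1/\delta_i)$, so that $L_{i+1}-L_i=A\log(1/\delta_i)$.

Let $L\ge L_0$, let $\nu$ be as in the definition of $a(L)$, and choose $n$ with $L_n\le L<L_{n+1}$. Apply (M) once and Proposition \ref{prop:square} $n$ times. We obtain
\[
\nu\sim\nu_n+\sum_{i<n}\mu_i,\qquad\|\nu_n\|\le C_*^{n+1},\quad|\nu_n|\le C_*^{n+1}\delta_n,\quad\|\mu_i\|\le C_*^{i+2}\delta_i^\gamma .
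\]
Here $\mu_i$ has mass zero and is carried by $\{t\le T-L+L_{i+1}\}$, while $\nu_n$ is carried by $\{T-L-C_0\le t\le T\}$.

We have $\delta_n\le e^{-(L-N)/(2A)}$, and $C_*^n$ is bounded by a polynomial in $L$. For small $\epsilon$, \eqref{eq:obs} therefore gives $|\nu_n(\Phi)|\le Ce^{-L/(64A)}$. Hence
\[
a(L)\le Ce^{-L/(64A)}+\sum_{i<n}C_*^{i+2}\delta_i^\gamma\,a(L-L_{i+1}).
\]
Choose $0<\kappa\le\min\{1/(64A),\gamma/(4A)\}$ with $e^{\kappa N}\le2$. Then $e^{\kappa L_{i+1}}\le2\delta_i^{-\gamma/2}$. By \eqref{eq:delta0}, the finite quantity $a^*(L)=\sup_{0\le L'\le L}e^{\kappa L'}a(L')$ satisfies $a^*(L)\le C+\frac12a^*(L)$. Thus $a(L)\le2Ce^{-\kappa L}$.
\end{proof}

\subsection{Loss of memory and decay of correlations}

From now on $\kappa$ may decrease from line to line, and constants may depend on $\vartheta$.

Let $f$ be a Lipschitz probability density on $M_{t_0}$ which vanishes on the boundary, and put $\nu_f=(\iota_{t_0})_*f$. The change of variables $q=p+e(\theta)$ preserves volume. For fixed $p$, the arcs of the circle $\theta\mapsto p+e(\theta)$ outside the scatterers carry beams. The variations of $f$ on these arcs have sum at most $C\|f\|_1$. By Lemma \ref{lem:cut}, each beam gives boundedly many fronts. So $\nu_f$ has a representation with nonnegative densities, and
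\[
\|\nu_f\|\le C\|f\|_1 .
\]
It is carried by $\{t\le t_0+\tau_{\max}\}$. Let $f'$ be another such density, at a time $t_0'\le t_0$. Theorems \ref{thm:abstract} and \ref{thm:verify} give, for $\vartheta=1$ and every functional $\Phi$ on $[T,T+\Delta]$ with $T\ge t_0$,
\begin{equation}\label{eq:memory}
|\E_f\Phi-\E_{f'}\Phi|\le Ce^{\Delta-\kappa(T-t_0)}(\|f\|_\vartheta+\|f'\|_\vartheta)\|\Phi\|_\vartheta .
\end{equation}

A $\vartheta$-Hölder density $f$ is within $C\eta^\vartheta\|f\|_\vartheta$ in $L^1$ of a density as above with Lipschitz norm at most $C\eta^{-1}\|f\|_\vartheta$. Hölder functionals have the same approximation in the uniform norm, by inf-convolution. Taking $\eta=e^{-\kappa(T-t_0)/4}$ extends \eqref{eq:memory} to all Hölder densities and functionals, with a smaller $\kappa$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
First let $f$ and $f'$ be Lipschitz and vanish on the boundary. We may assume that $T\ge t_0+\tau_{\max}$. Extend $g$ to a Hölder function on $\T^2\times\R^2$, and put
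\[
\Phi=g\Big(q(T),\frac{q(T+\eta)-q(T)}\eta\Big).
\]
Then $\|\Phi\|_\vartheta\le C\eta^{-1}\|g\|_\vartheta$, and $\Phi=g(q(T),v(T))$ unless there is a collision in $(T,T+\eta]$. By Lemmas \ref{lem:transport} and \ref{lem:front}, this event has probability at most $C\eta^{1/2}\|f\|_1$, and similarly for $f'$. With $\eta=e^{-\kappa(T-t_0)/2}$ we obtain \eqref{eq:memory} for $g(q(T),v(T))$ in place of $\Phi$. The approximation above extends this to Hölder densities.

Now let $f'$ be the constant density and let $t_0'\to-\infty$. The estimate shows that the distributions at time $T$ converge weakly to a probability measure $\mu_T$. Passing to the limit in the estimate proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By the same approximation, we may assume that $\vartheta=1$, that $f$ vanishes on the boundary, and that $L$ is large. Represent $\nu=\Pi_{T+L/2}\nu_f$ as in Lemma \ref{lem:transport}.

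Consider two points on one front of this representation. Their $j$th preimages lie on one front, at distance at most $4\lambda_0^j$. By Lemma \ref{lem:mirror} and \eqref{eq:front}, the corresponding collision times and points differ by $O(\lambda_0^{j/2})$. So the two paths are $Ce^{-\kappa L}$-close on $[t_0,T]$. We may therefore replace $\Phi_1$ on each front by its value at the midpoint, with an error $Ce^{-\kappa L}\|\Phi_1\|_1$.

Multiply the densities of the representation by these constants, and call the resulting measure $\nu_1$. Then $\nu_1-\nu_1(X)\nu$ has mass zero and strong norm at most $C\|f\|_1\sup|\Phi_1|$. It is carried by $\{t\le T+L/2+\tau_{\max}\}$. Theorem \ref{thm:abstract}, applied to this measure and to $\Phi_2$, gives the result.
\end{proof}

\subsection{Central limit theorem}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By $L^1$ approximation, it suffices to treat a Lipschitz initial density $f$, and we may take $T=n$ to be an integer. Put
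\[
\Phi_j=\int_j^{j+1}g_\omega(t,q(t),v(t))\,dt .
\]
On a unit time interval the velocity of a trajectory has bounded variation. Integration by parts gives $\int|v-\tilde v|^2dt\le C\sup|q-\tilde q|$ for any two trajectories. So the $\Phi_j$ are uniformly Hölder functionals. By Theorem \ref{thm:A}, $\E_f(S_ng)_\omega=O(1)$.

\emph{The variance.} Let $c_j(\omega)$ be the limit of $\Cov(\Phi_0,\Phi_j)$ when the trajectory starts from the constant density at a time tending to $-\infty$. By \eqref{eq:memory} the limit exists, and for each $j$,
\[
\Cov_f(\Phi_i,\Phi_{i+j})-c_j(\sigma^i\omega)\to0\qquad(i\to\infty).
\]
By Theorem \ref{thm:B}, these covariances and $c_j$ are $O(e^{-\kappa j})$, uniformly in $i$. Birkhoff's ergodic theorem then shows that, outside a null set independent of $f$,
\[
\frac1n\operatorname{Var}_f(S_ng)_\omega\to V=\E_{\mathbb P}\Big[c_0+2\sum_{j\ge1}c_j\Big].
\]

\emph{Higher cumulants.} Let $k\ge3$ and $j_1\le\dots\le j_k$, with gaps $p_i=j_{i+1}-j_i$. The joint cumulant of $\Phi_{j_1},\dots,\Phi_{j_k}$ is a polynomial in their mixed moments. It vanishes if these moments factor across one of the gaps. By Theorem \ref{thm:B}, for each $i$ it is therefore at most
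\[
C_k\exp\Big(\sum_{i'>i}p_{i'}-\kappa p_i\Big).
\]
Choose $i$ to maximize $(1+2/\kappa)^ip_i$. Then $\sum_{i'>i}p_{i'}\le\kappa p_i/2$ and $p_i\ge(j_k-j_1)/C_k$. So the joint cumulant decays exponentially in $j_k-j_1$, and the $k$th cumulant of $(S_ng)_\omega$ is $O(n)$. Hence all cumulants of $(S_ng)_\omega/\sqrt n$ converge to those of the centered normal law with variance $V$. This proves convergence in law.

\emph{Non-degeneracy.} Let $g=a\cdot v$ with $|a|=1$. The sum $c_0+2\sum_{j\geq1}c_j$ is defined for every slow motion. Consider motions with $\epsilon_k\to0$ which converge on bounded time intervals to a table at rest, and unit vectors $a_k\to a$. The series converges uniformly in $k$. By \eqref{eq:memory}, each $c_j$ is uniformly approximated by a covariance over a fixed finite time interval. These covariances converge by dominated convergence, as in the proof of (M).

The sums therefore converge to the asymptotic variance of $a\cdot q(T)$ for the table at rest. This variance is positive, because the limiting Gaussian law of a finite horizon periodic Lorentz gas is non-degenerate \cite{BS,BSC}. By compactness of $\mathbb K$, the sum is at least $C^{-1}$ for all unit vectors $a$ and all $\epsilon$-slow motions, once $\epsilon$ is small. So $V\ge C^{-1}$. The cumulant bounds apply equally to joint cumulants of the two coordinates of the displacement, which gives the last assertion.
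\end{proof}

\appendix

\section{Grazing lines}\label{app}

By compactness of $\mathbb K$, distinct scatterers are uniformly separated. Also, every segment of some fixed length contains a point at a definite depth inside a scatterer. For small $\epsilon$ this gives the constants $\tau_{\min}$ and $\tau_{\max}$.

Given a line $x$ and a scatterer $B$, let $y(t)$ be the signed distance from $q_x(t)$ to $B$ at time $t$, negative inside. The line stays near $B$ only for a bounded time. During that time, let $y_0$ be the same function with $B$ frozen. The function $y_0$ is convex, and $y-y_0=O(\epsilon)$. In a fixed collar of $\partial B$ the latter bound holds in $\Ci^2$, and positive curvature gives $|y_0'|+y_0''\ge C^{-1}$ there. So every critical point of $y$ in the collar is a uniformly non-degenerate minimum.

It follows that $\{y\le a\}$ is connected for $|a|\le r_0$, where $r_0$ is a small constant. Otherwise $y$ would have a local maximum between two components, and convexity of $y_0$ would place that maximum in the collar. In particular, a line enters $B$ at most once, and does so with $c>0$ if it meets the interior.

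Put $p_B(x)=\min y$. This is a Lipschitz function of $x$. Where $|p_B|<r_0$, the minimum is attained at a unique time $t_B$, which is also Lipschitz in $x$, and there $|\nn\cdot v|\le\epsilon$. By \eqref{eq:dq}, along a horizontal curve,
\begin{equation}\label{eq:graze}
\frac{dp_B}{d\theta}=(\nn\cdot v^\perp)(t_B-s).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
Only boundedly many scatterers can be reached from a beam within time $\tau_{\max}$, and we consider only these. We exclude the scatterer which a reflected front has just left. Every contact of a half-line of the beam with a scatterer occurs at a time at least $s+\tau_{\min}$.

Given an interval of length $\ell$, call $B$ \emph{critical} if it is tangent to one of the half-lines of the interval. By \eqref{eq:graze}, $p_B$ is then strictly monotone on the interval. So the half-lines which meet the interior of $B$ form an initial or a final subinterval. Their collisions with $B$ satisfy $c^2\le C\ell$, since $|\nabla c^2|\le C$ and $c$ vanishes at the tangency.

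A scatterer which is not critical is met by all half-lines of the interval or by none. Those which are met are met in a constant order, so only the first of them can be the next scatterer. It is the next scatterer on the complement of boundedly many initial and final subintervals, and this complement is an interval. The first two assertions follow.

For \eqref{eq:d}, the set $\{c<\eta^{1/3}\}$ has length $O(\eta^{2/3})$ by \eqref{eq:front}. Suppose that $c(x)\ge\eta^{1/3}$ and $d(x)\le\eta$, with $\eta$ small. Then the next scatterer is not constant on the ball of radius $2\eta$ about $x$. So the reflection of some point of this ball is tangent to a scatterer $B$ lying ahead. By Lemma \ref{lem:mirror}, the reflection of $x$ has $|p_B|\le C\eta^{2/3}$ and $t_B-s^+\ge\tau_{\min}/2$. By \eqref{eq:graze}, such points occupy a length $O(\eta^{2/3})$ in each short interval of the reflected beam. The beam has bounded length and $J\ge1$, so \eqref{eq:d} follows.
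\end{proof}

\end{document}
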